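\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,text={160mm,240mm},centering]{geometry}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\arabic*),font=\upshape}
\usepackage{hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\OO}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}

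\begin{document}

\title{The fifth homotopy group of $\TOP(4)/\OO(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\pi_5(\TOP(4)/\OO(4))$ has at most two elements and is generated by the class of one explicit diffeomorphism of the $4$-disk.
It follows that $\pi_5(\TOP(4)/\PL(4))=0$, and that smoothing theory detects only a finite quotient of the group of exotic diffeomorphisms of any compact $4$-manifold.
\end{abstract}

\maketitle

\section{Introduction}

For $n\ne4$, the difference between smooth and topological $n$-manifolds, and between their isotopies, is governed by the single space $\TOP(n)/\OO(n)$ \cite{KS}.
How much of the difference does this space account for when $n=4$?
Its homotopy groups enter whenever the two categories are compared by local methods.
A recent example is the theorem of Cha and Kim \cite{CK} that topologically isotopic surfaces with a dual sphere in the boundary are smoothly isotopic.

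Since the 1980s these groups have been known through degree four \cite[Theorem~8.7A]{FQ}:
\begin{equation}\label{eq:known}
\pi_i(\TOP(4)/\OO(4))=0\quad\text{for } i=0,1,2,4,\qquad \pi_3(\TOP(4)/\OO(4))=\Z/2 .
\end{equation}
They control the smoothings of the tangent bundle of a single $4$-manifold.
For isotopies one needs $\pi_5$, which as far as we know was not even known to be finitely generated.
We show that it has at most two elements.

Let $\Gamma=\pi_0\Diff_\partial(D^4)=\pi_0\Diff^+(S^4)$.
This group is abelian and we write it additively.
The topological derivative of the Alexander isotopy defines the \emph{Morlet homomorphism}
\[
\mu\colon\Gamma\longrightarrow\pi_5(\TOP(4)/\OO(4)).
\]
Let $\Theta\subset\Gamma$ be the subgroup generated by the twists along Montesinos twins with an unknotted component.
Gay and Hartman \cite{GH} showed that $\Theta$ is generated by one explicit twist $\theta$, and that $2\theta=0$.

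\begin{theoremalpha}\label{thm:main}
The group $\pi_5(\TOP(4)/\OO(4))$ is generated by $\mu(\theta)$.
In particular, it has order at most two and $\mu$ is surjective.
\end{theoremalpha}

We do not decide whether $\mu(\theta)$ vanishes.
The two consequences below do not depend on the answer.

For $n\ge5$, Kirby and Siebenmann proved that $\TOP(n)/\PL(n)\simeq K(\Z/2,3)$ \cite{KS}.
We find the exact range in which this persists for $n=4$.

\begin{corollaryalpha}\label{cor:PL}
$\pi_5(\TOP(4)/\PL(4))=0$.
Thus $\TOP(4)/\PL(4)\to\TOP/\PL\simeq K(\Z/2,3)$ is an isomorphism on $\pi_i$ for $i\le5$.
It is not an isomorphism on $\pi_6$.
\end{corollaryalpha}

\begin{proof}
The space $\PL(4)/\OO(4)$ is $4$-connected, and the PL form of Morlet's theorem, which holds in all dimensions, identifies its fifth homotopy group with $\Gamma$ \cite{Cerf,BL}; see also \cite{ST}.
So degrees $i\le4$ are covered by \cite[Theorem~8.7A]{FQ}, and there is an exact sequence
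\[
\pi_6(\TOP(4)/\PL(4))\to\Gamma\xrightarrow{\mu}\pi_5(\TOP(4)/\OO(4))\to\pi_5(\TOP(4)/\PL(4))\to0 .
\]
The last group vanishes by Theorem~\ref{thm:main}.
Kang, Park and Taniguchi construct a surjection $\Gamma\to\Z/2$ that vanishes on $\Theta$ \cite[Section~1]{KPT}.
Since $\Gamma=\Theta+\ker\mu$ by Theorem~\ref{thm:main}, we have $\ker\mu\ne0$.
\end{proof}

The assertion about $\pi_6$ is the only place where we use the recent preprint \cite{KPT}.

For a compact connected smooth $4$-manifold $M$, let $\mathcal S(M)$ be the space of \emph{formal smoothings}, that is, of lifts rel boundary of the tangent map $M\to B\TOP(4)$ to $B\OO(4)$.
A topological isotopy from the identity to a diffeomorphism $f$ gives a loop in $\mathcal S(M)$.
Call $f$ \emph{formally trivial} if this loop is null-homotopic for some such isotopy.
In other dimensions, formally trivial diffeomorphisms are smoothly isotopic to the identity.

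\begin{corollaryalpha}\label{cor:formal}
The group $\pi_1\mathcal S(M)$ is finite, of order dividing $2\,|H_2(M;\Z/2)|$.
Hence the formally trivial classes have finite index in the kernel of $\pi_0\Diff_\partial(M)\to\pi_0\Homeo_\partial(M)$.
\end{corollaryalpha}

\begin{proof}
By obstruction theory, $\pi_1\mathcal S(M)$ is filtered by subquotients of the groups
\[
H^i(M,\partial M;\pi_{i+1}(\TOP(4)/\OO(4))),\qquad 0\le i\le4.
\]
Apply \eqref{eq:known} and Theorem~\ref{thm:main}.
The group $\pi_1(\Homeo_\partial(M)/\Diff_\partial(M))$ surjects onto the kernel in the statement, and the formally trivial classes are the images of the elements that die in $\pi_1\mathcal S(M)$.
\end{proof}

The kernel in Corollary~\ref{cor:formal} can be infinitely generated, even for closed simply connected $M$ \cite{Ruberman}.

\subsection*{Related work}

The groups in \eqref{eq:known} were computed by Quinn \cite{Q82} for $i\le2$, by Lashof and Taylor \cite{LT} for $i=3$, and by Quinn \cite{Q86} for $i=4$.
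The last case rests on pseudo-isotopy theorems of Quinn, whose proofs were completed in \cite{GGHKP}; the topological one is also due to Perron \cite{Perron}.
In higher degrees the results we know of are lower bounds.
For instance, Lin and Xie \cite{LX} deduced from Watanabe's families \cite{Watanabe} that $\TOP(4)/\OO(4)$ is not rationally trivial.

The class $\theta$ is also represented by Watanabe's theta graph diffeomorphism and by a barbell diffeomorphism of Budney and Gabai \cite{BG,Kosanovic}.
Gabai, Gay and Hartman \cite{GGH} have announced that $\theta\ne0$ in $\Gamma$.
We do not use this.

\subsection*{Proof strategy}

Let $W_k=\#^k(S^2\times S^2)$.
We first identify $\pi_5(\TOP(4)/\OO(4))$ with a spin bordism group, so that every loop $\phi$ of homeomorphisms of $W_k$ has a derivative $\delta(\phi)$ in this group.
These derivatives generate.
To see this we represent a given class by a two-parameter family of smooth structures on $S^3\times\R$, stabilize, and cut the family along locally chosen smooth $3$-spheres.
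The use of $S^3\times\R$ and of stabilization follows \cite{LT,Q86}.
The use of local cross-sections is borrowed from the theory of cobordism categories \cite{GMTW}.

The group $\pi_1\Homeo(W_k)$ is unknown, and we do not compute it.
Instead we follow one standard system of $2$-spheres around $\phi$ and watch how it meets the dual system.
As in Quinn's treatment of pseudo-isotopies, all finger moves can be made to precede all Whitney moves.
This expresses $\delta(\phi)$ in terms of a \emph{single} homeomorphism that preserves two transverse sphere systems.
Their complement is simply connected, so the theorem of Orson and Powell \cite{OP} lets us generate all such homeomorphisms, up to isotopy, by explicit diffeomorphisms.
These are relatives of the moves on Whitney disks in \cite{Q86,Gabai,GGH}.
Each generator preserves a system of geometric duals, and a theorem of Gay \cite{Gay} then places its contribution in $\mu(\Theta)$.

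\subsection*{Organization of the paper}

Section~\ref{sec:prelim} collects the results we quote and defines $\delta$.
Section~\ref{sec:reduction} shows that the classes $\delta(\phi)$ generate.
Section~\ref{sec:pairs} treats homeomorphisms that preserve two sphere systems.
Section~\ref{sec:loops} puts loops in normal form and proves Theorem~\ref{thm:main}.

\section{Preliminaries on smoothings and sphere systems}\label{sec:prelim}

From now on manifolds are oriented and codimension zero embeddings preserve orientation.
A topological embedding of codimension zero is \emph{smooth near} a set if it is a diffeomorphism onto its image on a neighborhood of that set.
For an isotopy we require this of the track.
Paths are reparametrized to be stationary near their ends.
We write $\alpha*\beta$ for concatenation, $\bar\alpha$ for reversal, and $F=\TOP(4)/\OO(4)$.

\subsection{Results on 4-manifolds}

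We freely use Freedman's classification, Cerf's theorem $\Gamma_4=0$, and the parametrized isotopy extension theorem of Edwards and Kirby \cite{EK}.
We also use Quinn's theorems on smoothing handles of index at most one, on the relative existence and uniqueness of normal bundles, and on relative transversality \cite[8.1, 9.3, 9.5]{FQ}, \cite{Q88}.

\begin{theorem}[Stabilization]\label{thm:stable}\leavevmode
\begin{enumerate}
\item A compact connected $4$-manifold with vanishing Kirby--Siebenmann invariant is smoothable after connected sum with some $W_k$ \cite[8.6]{FQ}.
Homeomorphic compact connected oriented smooth $4$-manifolds are diffeomorphic after connected sum with some $W_k$ \cite{Gompf}.
\item If $X$ and $X'$ are homeomorphic closed simply connected smooth $4$-manifolds and $k$ is large, every isometry $H_2(X\#W_k)\to H_2(X'\#W_k)$ is induced by a diffeomorphism \cite{Wall}.
\item If a diffeomorphism $f$ of $W_g$ is the identity on a ball and on $H_2$, and $k$ is large, then $f\#\id$ is smoothly isotopic to the identity of $W_g\#W_k$ \cite{Kreck,Q86,GGHKP}.
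\end{enumerate}
\end{theorem}

The \emph{variation} of a homeomorphism $h$ of $X$ rel boundary is the map $v(h)\colon H_2(X,\partial X)\to H_2(X)$ given by $[x]\mapsto[x-hx]$.

\begin{theorem}[Orson--Powell {\cite[Theorem~A]{OP}}]\label{thm:OP}
Let $X$ be a compact simply connected spin $4$-manifold, and let $h$ be a homeomorphism rel boundary with $v(h)=0$.
If $\partial X$ is connected, then $h$ is topologically isotopic rel boundary to the identity.
If $\partial X$ consists of two $3$-spheres, then $h$ is isotopic rel boundary to the identity or to the Dehn twist along one of them.
\end{theorem}

\subsection{The difference class}

Let $\cB^s=B\Spin(4)$, and let $\cB^t$ be the $2$-connected cover of $B\TOP(4)$.
By \eqref{eq:known}, the homotopy fiber of $\cB^s\to\cB^t$ is $F$, and $\cB^t$ is $3$-connected.

\begin{lemma}\label{lem:hurewicz}
The natural map $\pi_5F\cong\pi_6(\cB^t,\cB^s)\to\Omega_6^{\Spin}(\cB^t,\cB^s)$ is an isomorphism.
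\end{lemma}

\begin{proof}
The map is the composite
\[
\pi_5F\to\pi_5^{\mathrm{st}}F\to\widetilde\Omega_5^{\Spin}(F)=\widetilde\Omega_6^{\Spin}(\Sigma F)\to\widetilde\Omega_6^{\Spin}(\cB^t/\cB^s).
\]
As $F$ is $2$-connected, the EHP sequence shows that the first map is onto, with kernel generated by Whitehead products of elements of $\pi_3F$.
This group is cyclic, and for its generator $x$ we have $[x,x]=x\circ[\iota_3,\iota_3]=0$.
The cofiber of the unit $\mathbb S\to M\Spin$ is $3$-connected.
Its smash product with $F$ is therefore $6$-connected, so the second map is an isomorphism.
Finally, $\cB^t$ has a cell structure with one $0$-cell and all other cells of dimension $p\ge4$.
The cofiber of $\Sigma F\to\cB^t/\cB^s$ is built from the corresponding spaces $\Sigma^{p+1}F$, so it is $7$-connected.
\end{proof}

A \emph{smoothing} of a rank four microbundle is a reduction of its structure group to germs of diffeomorphisms.
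Smoothings are classified by lifts to $B\OO(4)$.
Let $\xi$ be a spin microbundle of rank four over a smooth spin $5$-manifold $Q$ without boundary.
Let $\sigma$ and $\sigma'$ be smoothings of $\xi$ that agree outside the interior of a compact codimension zero submanifold $Q_0$.
They give a smoothing of $\xi\times I$ over the boundary of $Q_0\times I$.
By Lemma~\ref{lem:hurewicz} this defines the \emph{difference class}
\[
d(Q;\sigma,\sigma')\in\Omega_6^{\Spin}(\cB^t,\cB^s)=\pi_5F .
\]
Three properties follow directly from the definition.
\begin{enumerate}[label=(D\arabic*)]
\item The class is additive for disjoint unions. It is unchanged if $Q$ is replaced by an open subset containing the closure of the set where $\sigma\ne\sigma'$.
\item It vanishes if $Q=\partial P$ and all the data extend over $P$, with the smoothings agreeing outside a compact set.
\item If $Q=\R^5$, $\sigma$ is the standard smoothing of the trivial bundle, and $\sigma'$ is given by a compactly supported map $\R^5\to F$, then $d$ is the class of that map.
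\end{enumerate}
We use $d$ only when the components of $Q$ are simply connected, so the spin structures are unique.

A \emph{family of smooth structures} on a $4$-manifold $M$ over a smooth manifold $T$ is a smooth structure $\sigma$ on $M\times T$ for which the projection to $T$ is a submersion.
We write $\sigma_b$ for the structure on the fiber over $b$, and call $\sigma$ \emph{constant} where it is a product.
A family induces a smoothing of the vertical tangent microbundle, again written $\sigma$.

Let $M$ be a simply connected spin $4$-manifold without boundary, with smooth structure $\sigma$.
Let $\chi=\{\chi_t\}$ be a compactly supported topological isotopy between two diffeomorphisms of $M$.
Define
\[
\delta(\chi)=d(M\times(0,1);\sigma,\chi^*\sigma)\in\pi_5F .
\]
By (D1) and (D2), $\delta$ vanishes on smooth isotopies, adds under concatenation, and is invariant under homotopy rel endpoints.
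It is unchanged by composing with a fixed diffeomorphism on either side.
So it also adds under pointwise composition of isotopies.
If $M=\R^4$ and $\chi_0=\id$, then $\chi$ is homotopic to the Alexander isotopy, and with a suitable sign convention (D3) gives
\begin{equation}\label{eq:morlet}
\delta(\chi)=\mu(\chi_1).
\end{equation}

\subsection{Sphere systems and surgery}\label{subsec:systems}

Let $N=W_k$ with $k\ge1$.
A \emph{system} is an ordered collection $C=C_1\sqcup\dots\sqcup C_k$ of disjoint oriented smooth $2$-spheres in $N$ with trivial normal bundles, such that the manifold $N_C$ obtained by surgery on $C$ is diffeomorphic to $S^4$.
The exterior $N\sm\nu C$ is the exterior of some circles in $S^4$, so it is simply connected.
A map \emph{preserves} $C$ if it preserves each oriented component.

Let $K$ be a union of transverse smooth spheres in $N$, with set of double points $\Pi$.
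Suppose that $h$ is smooth near $K$ and fixes $K$ pointwise.
Then $dh=\id$ at $\Pi$.
The winding numbers of the normal derivative of $h$, along paths in the spheres with ends in $\Pi$, define a class
\[
w(h)\in H^1(K,\Pi;\Z)
\]
which is additive in $h$.
By uniqueness of tubular neighborhoods, if $w(h)=0$ then a smooth ambient isotopy fixing $K$ makes $h$ the identity near $K$.
If each sphere contains at most one double point, then $H^1(K,\Pi)=0$.
Since $\Diff^+(S^2,\mathrm{pt})$ is connected, every diffeomorphism preserving such spheres is isotopic, through diffeomorphisms preserving them, to one that is the identity near $K$.

In particular, a diffeomorphism $h$ that preserves a system $C$ can be made the identity on $\nu C$.
It then induces a diffeomorphism of $N_C\cong S^4$, and so a class
\[
h_C\in\Gamma .
\]
The identification with $S^4$ does not matter because $\Gamma$ is abelian.
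Two ways of making $h$ the identity on $\nu C$ differ by twists along $\partial\nu C$ by loops in $\SO(3)\times\SO(2)$.
These twists become trivial in $N_C$, since the action extends over $D^3\times S^1$.
Thus $h\mapsto h_C$ is a homomorphism, and it is invariant under isotopies that preserve $C$.
For any diffeomorphism $g$ we have $(ghg^{-1})_{gC}=h_C$.

\begin{lemma}\label{lem:dual}
Let $C$ be a system and $C'$ a collection of $k$ disjoint oriented spheres with trivial normal bundles.
Suppose that $C_i\cap C'_j=\emptyset$ for $i\ne j$, and that each $C_i'$ either equals $C_i$ or meets it transversely in one point.
Then $C'$ is a system, and $h_C=h_{C'}$ for every diffeomorphism $h$ that preserves both.
\end{lemma}

\begin{proof}
Make $h$ the identity near $C\cup C'$ and do surgery on the common spheres.
Each remaining pair has a neighborhood which is a punctured $S^2\times S^2$, and surgery on either sphere turns it into a ball.
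So $N_C$ and $N_{C'}$ are obtained by attaching balls to the same manifold, and $h$ is supported in that manifold.
\end{proof}

We call $C$ and $C'$ \emph{dual} if the second alternative holds for all $i$.
Disjoint systems are \emph{parallel} if corresponding components cobound disjoint copies of $S^2\times I$, compatibly with orientations.
A system is \emph{standard} if it consists of one factor sphere from each summand of $W_k$.

\begin{theorem}[Gay {\cite[Theorem~4]{Gay}}]\label{thm:gay}
Let $C'$ and $C''$ be parallel standard systems.
Let $\phi_t$ be a smooth isotopy of $N$ such that $\phi_0=\id$, $\phi_1$ is the identity near $C''$, and $\phi_t(C'')\cap C'=\emptyset$ for all $t$.
Then $(\phi_1)_{C''}\in\Theta$.
\end{theorem}

In the language of \cite{Gay}, $(\phi_1)_{C''}$ is, up to sign, the monodromy of fiberwise surgery on the loop $\phi_t|_{C''}$.

\begin{lemma}\label{lem:parallel}
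If a system $C$ is parallel to a standard system $C'$, and a diffeomorphism $h$ preserves both, then $h_C-h_{C'}\in\Theta$.
\end{lemma}

\begin{proof}
Make $h$ the identity near $C\cup C'$.
Let $C''$ be a standard parallel of $C'$ inside a tubular neighborhood on which $h=\id$.
Then $h_{C''}=h_{C'}$.
Sliding along the product regions gives an ambient isotopy $s_t$ that fixes $C'$ and has $s_1(C'')=C$.
Theorem~\ref{thm:gay} applies to $\phi_t=h^{-1}s_t^{-1}hs_t$, and $(\phi_1)_{C''}=h_C-h_{C''}$.
\end{proof}

Let $\cH_C$ be the group of homeomorphisms of $N$ that preserve $C$ and are smooth near $C$.
Paths in $\cH_C$ are required to be smooth near $C$.

\begin{lemma}\label{lem:surgery}
If $g$ is a path in $\cH_C$ from the identity to a diffeomorphism $h$, then $\delta(g)=\mu(h_C)$.
\end{lemma}

\begin{proof}
Choose a smooth ambient isotopy $u_t$ that agrees with $g_t$ near $C$.
Replacing $g_t$ by $u_t^{-1}g_t$ changes neither side, so we may assume that $g_t$ is the identity on $\nu C$.
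It then induces an isotopy of $N_C\cong S^4$ supported away from a point.
Apply (D1) and \eqref{eq:morlet}.
\end{proof}

\section{Generating \texorpdfstring{$\pi_5(\TOP(4)/\OO(4))$}{the fifth homotopy group} by loops of homeomorphisms}\label{sec:reduction}

This section establishes the following reduction.

\begin{proposition}\label{prop:generate}
The group $\pi_5F$ is generated by the classes $\delta(\phi)$, where $k\ge1$ and $\phi$ is a loop in $\Homeo(W_k)$ based at the identity.
\end{proposition}

A \emph{slab} in $S^3\times\R$ is the product of $S^3$ with a bounded interval.
Fix a line $\ell=\mathrm{pt}\times\R$.

\begin{lemma}\label{lem:family}
Let $a\in\pi_5F$.
There are a family $\sigma$ of smooth structures on $S^3\times\R$ over $S^2$, a handle decomposition $S^2=T_1\cup\dots\cup T_n$ obtained by thickening a triangulation, and open slabs $U_1,\dots,U_n\subset S^3\times(1,\infty)$ with disjoint closures, numbered from left to right, with these properties.
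\begin{enumerate}
\item $d(S^3\times0\times S^2;\sigma_{\mathrm{std}},\sigma)=a$.
\item $\sigma$ is constant and standard near $\ell$. For each $b$, the smoothing of the tangent microbundle given by $\sigma_b$ is homotopic to the standard one.
\item $\sigma$ is constant on $U_v$ over a neighborhood of $T_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The homomorphism $J\colon\pi_3\SO(4)\to\pi_7S^4$ is onto, and composition with the Hopf class maps $\pi_7S^4$ onto $\pi_8S^4\cong(\Z/2)^2$ \cite{Toda}.
So $J\colon\pi_4\SO(4)\to\pi_8S^4$ is a surjection between groups of order four.
It factors through $\pi_4\TOP(4)$, so $\pi_4\OO(4)\to\pi_4\TOP(4)$ is injective.
Hence $a$ lifts to $\pi_5\TOP(4)$.

Represent the lift by a map $S^3\times S^2\to\TOP(4)$ supported in a small disk away from $\mathrm{pt}\times S^2$.
Use it to twist the derivative of the polar coordinate embedding $S^3\times\R\to\R^4$.
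Now $S^3\times\R$ is obtained from a neighborhood of $\ell$ by attaching one handle $D^3\times\R$.
By the topological immersion theorem \cite{Lees}, \cite[Appendix]{RS}, the twisted derivative is homotopic to the derivative of a family of topological immersions $\alpha_b\colon S^3\times\R\to\R^4$, $b\in S^2$, which are standard near $\ell$.
Pull back the smooth structure of $\R^4\times S^2$ by $(x,b)\mapsto(\alpha_b(x),b)$.
With the appropriate direction of twisting, the resulting family satisfies (1) and (2).

Fix three disjoint compact slabs $Z_0,Z_1,Z_2$ in $S^3\times(1,\infty)$.
For $b$ near a given $b_0$, there is a continuous family of embeddings $j_b$ of a neighborhood of $Z_i$ such that $\alpha_bj_b=\alpha_{b_0}$ and $j_{b_0}$ is the inclusion.
They are the identity near $\ell$.
By isotopy extension, the maps $j_b|_{Z_i}$ extend to a family of homeomorphisms which are supported in a slightly larger slab, are the identity near $\ell$, and equal the identity at $b_0$.

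Choose the triangulation so fine that each handle $T$ lies in such a neighborhood of some $b_0$, for $i$ equal to the index of $T$.
Since $T$ is a disk, $b\mapsto j_b$ extends from a neighborhood of $T$ to $S^2$ so as to be the identity outside a slightly larger disk.
Handles of equal index are disjoint.
So the resulting homeomorphisms of $S^3\times\R\times S^2$ have disjoint supports.
After pulling $\sigma$ back by all of them, $\sigma$ is constant on the interior of $Z_i$ near each handle of index $i$.
Properties (1) and (2) persist.
Take the $U_v$ to be thin slabs in the appropriate $Z_i$, and renumber.
\end{proof}

\begin{lemma}\label{lem:sphere}
Let $U$ be $S^3\times\R$ with a smooth structure whose tangent smoothing is homotopic to the standard one.
There is a compact connected smooth $4$-manifold $K\subset U$, with two boundary components each separating the ends of $U$, with the following property.
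For large $g$, a smooth $3$-sphere cuts $K\#W_g$ into two pieces of signature zero, each containing one component of $\partial K$.
\end{lemma}

\begin{proof}
On each side of $S^3\times0$ choose a closed connected smooth hypersurface that separates the ends.
Let $K$ be the region between them.
The sphere $S^3\times0$ gives a topological splitting $K=K_-\#K_+$.
Both summands have zero intersection form.
The tangent smoothing extends over the two capping balls by hypothesis, so both have zero Kirby--Siebenmann invariant.
By Theorem~\ref{thm:stable}(1), stabilizations of $K_\pm$ admit smooth structures, and their smooth connected sum is stably diffeomorphic to $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generate}]
Take $a\in\pi_5F$ and the data of Lemma~\ref{lem:family}.
Since $\sigma$ is constant near $\ell$, we may form connected sums with $S^2\times S^2$ at points of $\ell$ in all fibers at once.
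Do so in each $U_v$, and call the resulting topological manifold $M$.
Lemma~\ref{lem:sphere} gives a separating $3$-sphere $\Sigma_v$ in the stabilized slab $U_v$ which is smooth for $\sigma_b$ when $b$ is near $T_v$.
Put $\Sigma_0=S^3\times0$.
For $u<v$, let $M_{uv}$ be the compact region between $\Sigma_u$ and $\Sigma_v$.

Each $M_{uv}$ is simply connected and spin, and has signature zero by Novikov additivity.
It is therefore homeomorphic to a twice punctured $W_g$.
Using this for consecutive indices, choose a single smooth structure $\sigma^0$ on $M$ in which every $M_{uv}$ is diffeomorphic to a twice punctured $W_g$.
We may take $\sigma^0$ to be standard near $\Sigma_0$, and equal near $\Sigma_v$ to the structures $\sigma_b$, $b\in T_v$.
We may also take it to be standard on a small ball centered on $\ell$ between each pair of consecutive slabs.
In these balls we can stabilize $\sigma$ and $\sigma^0$ simultaneously.

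The handles $T_v$ meet along arcs, which we call \emph{edges}.
The ends of the edges are the points where three handles meet.
Let $b_*\in T_u\cap T_v\cap T_w$ be such a point, with $u<v<w$.
We next arrange that $\sigma=\sigma^0$ on $M_{uw}$ over a neighborhood of $b_*$.

The structures $\sigma_{b_*}$ and $\sigma^0$ agree near $\partial M_{uv}$.
Cap off with two balls and apply Theorem~\ref{thm:stable}(2).
After enough stabilizations there is a diffeomorphism $(M_{uv},\sigma_{b_*})\to(M_{uv},\sigma^0)$ which is the identity near the boundary and on $H_2$.
Compose it with a boundary Dehn twist if necessary.
By Theorem~\ref{thm:OP} it is then topologically isotopic to the identity rel a collar.
The same applies to $M_{vw}$.
There are finitely many points $b_*$, so one round of stabilization serves for all of them.

By Ehresmann's theorem, for $b$ in a small disk about $b_*$ we now have $\sigma_b=\chi_b^*\sigma^0$ on $M_{uw}$.
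Here $\chi_b$ is a continuous family in the identity component of the group of homeomorphisms of $M_{uw}$ that fix collars of $\Sigma_u$, $\Sigma_v$ and $\Sigma_w$.
Extend this family so that it is the identity outside a slightly larger disk, and push $\sigma$ forward by it.
This gives the desired equality near $b_*$.
It does not change $\sigma$ near $\Sigma_0\times S^2$ or near any of the sets $\Sigma_x\times T_x$.

Now consider the following subset of the smooth spin manifold $(M,\sigma^0)\times S^2$:
\[
P=\bigcup_{v=1}^n M_{0v}\times T_v .
\]
Its frontier consists of $\Sigma_0\times S^2$, the sets $\Sigma_v\times T_v$, and a wall $M_{vw}\times e$ for each edge $e\subset T_v\cap T_w$ with $v<w$.
We have $\sigma=\sigma^0$ near the sets $\Sigma_v\times T_v$ and near the boundary of each wall.
All corners of $P$ lie there, and we round them.
Then (D1) and (D2) give
\[
a=\sum_e\pm\,d\bigl(\operatorname{int}(M_{vw}\times e);\sigma^0,\sigma\bigr).
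\]

Apply Ehresmann's theorem over an edge $e\cong[0,1]$.
On $M_{vw}$ it gives $\sigma_t=\chi_t^*\sigma^0$, where $\chi$ is a topological isotopy rel a collar from the identity to a diffeomorphism.
Capping off, we regard $\chi$ as an isotopy of some $W_g$ that is the identity on a ball.
The term for $e$ is $\pm\delta(\chi)$.
By Theorem~\ref{thm:stable}(3), $\chi\#\id$ can be closed up by a smooth isotopy to a loop $\phi$ in some $\Homeo(W_k)$, and $\delta(\phi)=\delta(\chi)$.
\end{proof}

\section{Homeomorphisms preserving two sphere systems}\label{sec:pairs}

\subsection{Standard pairs}\label{subsec:standard}

We fix a model for the finger move.
In $\R^4$, with coordinates $(x,y,z,u)$, let $V$ be a large closed ball, and let
\[
V_A=V\cap\{y=0,\ u=1\},\qquad V_B=V\cap\{z=0,\ u=0\}.
\]
The \emph{core} is the segment $0\le u\le1$ of the $u$-axis.
Let $r_t$ be a smooth isotopy, supported in the interior of $V$, which moves points in the $u$-direction and carries $V_B$ to $\{z=0,\ u=t\eta(x^2+y^2)\}$.
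Here $\eta$ is a bump function with $\eta(0)=2$ and with negative derivative wherever it is positive.
Then $r_1V_B$ meets $V_A$ in two points.
They are paired by the Whitney disk $\{y=z=0,\ 1\le u\le\eta(x^2)\}$, whose boundary consists of two \emph{Whitney arcs}.
The ball $V$ is a regular neighborhood of this disk, compatibly with the two sheets.
We take $r_t$ to commute with the sign changes of $x$, $y$ and $z$.
These symmetries change the orientations of $V$, $V_A$ and $V_B$ independently.

In the $i$th summand of $N=W_k$, let
\[
A_i=S^2\times y_0,\quad A_i'=S^2\times y_1,\quad B^0_i=x_0\times S^2,\quad B_i'=x_1\times S^2 .
\]
Let $Y^0_i$ be the product of $S^2$ with an arc from $x_0$ to $x_1$, and let $p_i=A_i\cap B_i^0$.
A \emph{finger of type} $(i,j)$ is a smooth embedding $c\colon V\to N$ with $c^{-1}(A)=V_A$, $c^{-1}(B^0)=V_B$, $c(V_A)\subset A_i$ and $c(V_B)\subset B^0_j$, preserving all three orientations.

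\begin{lemma}\label{lem:fingers}
Two collections of disjoint fingers with the same number of each type are isotopic through such collections.
\end{lemma}

\begin{proof}
Fingers can be shrunk toward their cores.
The complement of $A\cup B^0$ is simply connected, so the two collections of cores are isotopic.
It remains to compare normal framings of a core, which are prescribed up to $\SO(2)$ at the ends.
They are homotopic because $\pi_1\SO(2)\to\pi_1\SO(3)$ is onto.
\end{proof}

Given integers $n_{ij}\ge1$, choose disjoint fingers, $n_{ij}$ of type $(i,j)$.
Choose them to miss $A'\cup B'$ and to satisfy $c^{-1}(Y^0)=V\cap\{z=0,\ u\le0\}$.
Let $\rho_t$ be the isotopy of $N$ which is $cr_tc^{-1}$ on each finger, and put $B=\rho_1B^0$ and $Y=\rho_1Y^0$.
We call $(A,B)$ a \emph{standard pair}, and write $\Pi=A\cap B$.
It has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item $B'$ is dual to $A$, and is parallel to $B$ through $Y$. Likewise $A'$ is dual to $B$ and parallel to $A$.
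\item $Y\cap A_i$ is the disjoint union of the Whitney arcs in $A_i$ and an arc from $p_i$ to $A_i\cap B_i'$.
\item $A\cup B$ is connected.
\end{enumerate}

Let $G$ be the group of diffeomorphisms $h$ that preserve $A$ and $B$ and satisfy $h_B-h_A\in\Theta$.
By (P1) and Lemmas~\ref{lem:dual} and~\ref{lem:parallel},
\begin{equation}\label{eq:criterion}
\text{a diffeomorphism preserving $A$, $B$, and one of $A'$, $B'$ lies in $G$.}
\end{equation}

\begin{proposition}\label{prop:pairs}
Every element of $\cH_A\cap\cH_B$ is joined to an element of $G$ by a path in $\cH_A\cap\cH_B$.
\end{proposition}

We will use elements of $G$ to correct a given homeomorphism first on the spheres, then on their normal bundles, and finally on their exterior.

\subsection{Diffeomorphisms of the spheres}

Call two points of $\Pi$ \emph{similar} if they lie in the same $A_i\cap B_j$ and have the same sign.

\begin{lemma}\label{lem:braid}
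Let $\beta$ be a diffeomorphism of $B$ that preserves each oriented component.
\begin{enumerate}
\item If $\beta$ fixes $\Pi$ pointwise, there is $h\in G$ with $h|_B=\beta$ and $h|_A=\id$. The same holds with $A$ and $B$ exchanged.
\item If $\beta$ exchanges two similar points $p$, $q$ and fixes the rest of $\Pi$, there is $h\in G$ with $h|_B=\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in $S^4=N_{B'}$.
There $B$ is an unlink, bounding the disjoint balls $\widehat Y_j$ obtained by capping off $Y_j$.
Reading intersections with these balls identifies $\pi_1(S^4\sm B)$ with a free group.
The punctured sphere $A_i\sm\nu B'$ extends radially to a disk $D_i$ bounded by the $i$th surgery circle.
Put $D=\bigsqcup D_i$, and choose base points $z_i\in\partial D_i$.

In case (1), let $\tau=\id_D$.
In case (2), property (P2) gives an arc in $D$ from $p$ to $q$ whose interior misses $\widehat Y$.
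Let $\tau$ be the half twist about this arc.
The loops around $p$ and $q$, based along the arc, each cross $\widehat Y$ once, in the same ball and with the same sign.
So they are equal in $\pi_1(S^4\sm B)$.
In both cases, therefore, precomposition with $\tau$ does not change the homomorphisms
\begin{equation}\label{eq:hom}
\pi_1(D_i\sm\Pi,z_i)\longrightarrow\pi_1(S^4\sm B,z_i).
\end{equation}

Extend an isotopy from $\id_B$ to $\beta$ to an ambient isotopy supported near $B$.
Let $e_0$ be the restriction of its final map to $D$, and let $e_1=\tau\colon D\to S^4$.
These embeddings meet $B$ transversely, exactly at $\Pi$.
They agree on $\Pi$, have the same signs there, and induce the same homomorphisms \eqref{eq:hom}.
We claim that an ambient isotopy fixing $B$ pointwise carries $e_0$ to $e_1$.

First make them agree near $\Pi$.
In $D_i$ choose arcs from $z_i$ to the points of $\Pi\cap D_i$, disjoint except at $z_i$.
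The two images of the arc ending at $x$ differ by an element of the free group that commutes with a meridian at $e_1(x)$.
This element is thus a power of the meridian.
Remove it by rotating the normal planes of $B$ through full turns near $e_1(x)$.
The two images of each arc are now homotopic rel ends in the exterior of $B$.
By general position in dimension four, an isotopy of the exterior makes them all agree.
Since $\pi_1S^2=0$, we can also match the normal directions to the arcs that are tangent to the disks.
Now $e_0=e_1$ on a neighborhood of a union of trees containing $\Pi$.
The disks shrink into this neighborhood by an isotopy fixed near $\Pi$, and the claim follows by isotopy extension.

We have obtained a diffeomorphism of $S^4$ that equals $\beta$ on $B$ and $\tau$ on $D$.
Its derivative normal to $D$ is null-homotopic along $\partial D$, because it extends over $D$.
Without changing it on $B\cup D$, we can therefore make it the identity on the copies of $D^3\times S^1$ added in the surgery.
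Undoing the surgery gives $h$, which lies in $G$ by \eqref{eq:criterion}.
Case (1) used only (P1), which is symmetric in $A$ and $B$.
\end{proof}

\subsection{Twisting the normal bundles}

Call a class in $H^1(A\cup B,\Pi;\Z)$ \emph{even} if it is even on every loop in $A\cup B$.
Suppose that $h$ is smooth near $A\cup B$ and fixes it pointwise.
Since $\pi_1\SO(2)\to\pi_1\SO(4)$ is reduction modulo two, $w(h)$ is even exactly when $h$ preserves the spin structure near $A\cup B$.
This holds whenever $h$ is a homeomorphism of $N$, because the spin structure on the tangent microbundle of $N$ is unique.

For $J\subset\{1,\dots,k\}$, call a finger of type $(i,j)$ \emph{$J$-free} if $i\notin J$ and $j\in J$.

\begin{lemma}\label{lem:triangular}
Suppose that an even class $w$ vanishes on both Whitney arcs of every finger that is not $J$-free.
Then $w=w(h)$ for some $h\in G$ that fixes $A\cup B$ pointwise.
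\end{lemma}

\begin{proof}
Let $B^J$ be obtained from $B^0$ by performing only the $J$-free finger moves.
Let $V_J$ be the union of the images of the other fingers.
Put $C_j=A_j$ for $j\in J$, and $C_i=B_i^0=B_i^J$ for $i\notin J$.
Each sphere of $C$ meets the other spheres of $A\cup B^J$ in just one point.
Lemma~\ref{lem:dual} applies to the pairs $(A,C)$ and $(C,B^J)$.

Let $R=\nu(A\cup B^J)\cup V_J$, a neighborhood of $A\cup B^J$ with $1$-handles attached.
Surgery on $C$ turns the other spheres of $A\cup B^J$ into disks bounded by the surgery circles.
It turns $R$ into a regular neighborhood $R_C\subset N_C\cong S^4$ of these disks and some arcs.
The disks meet only in points and have free boundaries, so their union collapses to a graph.
Thus $R_C$ is a union of $0$- and $1$-handles.

By hypothesis, $w$ is represented by a map $A\cup B\to\SO(2)$ that is trivial near $\Pi$ and near $V_J$.
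Rotating the normal disks by this map defines a diffeomorphism $\gamma$ of $R$ which is the identity on $V_J$.
Every loop in $R$ is homotopic into $A\cup B$, and $w$ is even.
So $\gamma$ preserves the spin structure.

We claim that $\gamma$ extends over $N$.
After composing with a diffeomorphism of $N$, we may regard $\gamma$ as an embedding $R\to N$ that is the identity on a thin tubular neighborhood $\nu C$.
It induces an embedding $R_C\to N_C$.
The spin structures of $N$ and $N_C$ agree on the simply connected manifold $N\sm\nu C$, and every loop in $R_C$ can be pushed into $R\sm\nu C$.
Hence this embedding induces the same spin structure as the inclusion.
Two such embeddings of a $1$-handlebody in $S^4$ are ambient isotopic: the cores are isotopic, and the spin structure determines the framings of the $1$-handles.
So the embedding extends to a diffeomorphism of $N_C$.
Undoing the surgery proves the claim.

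Let $h$ be the extension.
It fixes $A$, $B$ and $B^J$ pointwise, and $w(h)=w$.
Lemma~\ref{lem:dual} gives $h_A=h_C=h_{B^J}$.
Since $h$ is the identity on $V_J$, it commutes with the remaining finger moves, so $h_{B^J}=h_B$.
\end{proof}

\begin{lemma}\label{lem:twist}
Every even class is $w(h)$ for some $h\in G$ that fixes $A\cup B$ pointwise.
\end{lemma}

\begin{proof}
The classes so realized form a subgroup of $H^1(A\cup B,\Pi)=H^1(A,\Pi)\oplus H^1(B,\Pi)$.
For $p\in\Pi$, let $a_p$ and $b_p$ be the coboundaries, in the two summands, of the indicator function of $p$.
The classes $a_p\pm b_p$ are even, since $a_p+b_p$ vanishes on loops.

We show that both are realized when $p\in A_i\cap B_j$ is an intersection point created by a finger, provided that $p$ is similar to $p_i$ if $i=j$.
If $i\ne j$, use Lemma~\ref{lem:triangular} with $J=\{j\}$.
If $i=j$, that lemma with $J=\emptyset$ realizes $a_{p_i}\pm b_{p_i}$.
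Conjugate by an element of $G$ that takes $p_i$ to $p$, which exists by Lemma~\ref{lem:braid}(2).

Every finger has such a point $p$.
The values of an even class on the two Whitney arcs of the finger have even sum.
So subtracting an integer combination of $a_p+b_p$ and $a_p-b_p$ makes both values zero, without changing the values on other Whitney arcs.
Do this for every finger, and apply Lemma~\ref{lem:triangular} with $J=\emptyset$ to what remains.
\end{proof}

\subsection{Homeomorphisms of the exterior}

Let $E$ be the exterior of a thin regular neighborhood of $A\cup B$.
Its boundary is connected by (P3).
It is simply connected, because the meridians of $A$ and $B$ bound punctured copies of $B'$ and $A'$.
The spheres of $A\cup B$ form a basis of $H_2(N)$, so $H_2(E)\to H_2(N)$ is zero.
Consequently the intersection form of $E$ vanishes, and
\begin{equation}\label{eq:H2}
H^1(A\cup B)\cong H_3(N,E)\cong H_2(E).
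\end{equation}

\begin{lemma}\label{lem:barbell}
The variation of any homeomorphism of $E$ rel boundary is the variation of an element of $G$ supported in the interior of $E$.
\end{lemma}

\begin{proof}
Since the intersection form vanishes, variations add under composition and are skew-symmetric \cite{OP}.
They thus lie in $\Lambda^2H_2(E)$, viewed as a group of maps $H_2(E,\partial E)\cong H_2(E)^*\to H_2(E)$.

We claim that $H_2(E)$ is generated by disjoint smooth spheres in $E\sm B'$.
Write a neighborhood of $A_i\cup B_i'$ as $(S^2\times D^2)\cup(D'\times S^2)\subset S^2\times S^2$, where $A_i=S^2\times0$ and $D'$ is a small disk about $x_1$.
We may assume that $B$ meets it in the disks $p\times D^2$ for $p\in\Pi\cap A_i$, and that the neighborhood removed to form $E$ is much thinner.
Choose disjoint circles $\gamma_p\subset S^2$ such that $\gamma_p$ bounds a disk meeting $\Pi$ only in $p$, and meets $D'$ in one arc $\epsilon_p$ that misses $x_1$.
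Under \eqref{eq:H2}, the tori $\gamma_p\times\partial D^2$ correspond up to sign to the images of the classes $a_p$, which generate $H^1(A\cup B)$.
Let $D_\infty$ be the disk complementary to $D^2$.
The sphere
\[
S_p=\bigl((\gamma_p\sm\epsilon_p)\times\partial D^2\bigr)\cup(\partial\epsilon_p\times D_\infty)
\]
differs from the torus by the boundary of $\epsilon_p\times D_\infty\subset E$.
Rounding corners proves the claim.

The spheres $S_p$ have trivial normal bundles.
Join $S_p$ to $S_q$ by an arc in $E\sm B'$.
The barbell diffeomorphism supported near this union has variation $\pm S_p\wedge S_q$ \cite[Section~5]{BG}.
It lies in $G$ by \eqref{eq:criterion}.
These variations generate $\Lambda^2H_2(E)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
Let $h\in\cH_A\cap\cH_B$.
It suffices to reduce $h$ to the identity by paths and by composition with elements of $G$.
The permutation of $\Pi$ induced by $h$ preserves similarity classes.
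By Lemma~\ref{lem:braid}(2) we may assume that it is trivial, and by Lemma~\ref{lem:braid}(1) that $h$ fixes $A\cup B$ pointwise.
By Lemma~\ref{lem:twist} we may assume that $w(h)=0$, and hence that $h$ is the identity outside $E$.
By Lemma~\ref{lem:barbell} we may assume that $v(h|_E)=0$.
Theorem~\ref{thm:OP} now gives an isotopy to the identity supported in $E$.
\end{proof}

\section{Loops of homeomorphisms}\label{sec:loops}

We keep the notation $N$, $A$, $B^0$, $V$ and $r_t$ of Section~\ref{subsec:standard}.

\subsection{General position for topological isotopies}

Call a homeomorphism $\psi$ of $N$ \emph{regular} if it is smooth near $B^0\cap\psi^{-1}(A)$ and $\psi(B^0)$ is transverse to $A$.
A \emph{regular path} is a path $\psi_t$ of regular homeomorphisms which is smooth near $\{(x,t):x\in B^0,\ \psi_t(x)\in A\}$.

\begin{lemma}\label{lem:regular}
A path starting at a regular homeomorphism $\psi_0$ is regular if and only if $\psi_t=g_t\psi_0g'_t$, where $g$ and $g'$ are paths from the identity in $\cH_A$ and $\cH_{B^0}$.
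\end{lemma}

\begin{proof}
A path of this form is clearly regular.
Conversely, let $\psi_t$ be regular.
By transversality there is a smooth ambient isotopy $u_t$ that preserves $A$ and carries $\psi_0(B^0)$ to $\psi_t(B^0)$ near the intersection points.
The germs of $\psi_0^{-1}u_t^{-1}\psi_t$ at $B^0\cap\psi_t^{-1}(A)$ are smooth and preserve $B^0$.
They extend to a smooth ambient isotopy $u_t'$ that preserves $B^0$.
Replacing $\psi_t$ by $u_t^{-1}\psi_t(u'_t)^{-1}$, we may assume that $\psi_t$ is independent of $t$ near the intersection points.
Now the identity near $A$ and $\psi_t\psi_0^{-1}$ near $\psi_0(B^0)$ define an isotopy of a neighborhood of $A\cup\psi_0(B^0)$.
Extend it, after shrinking the neighborhood, to an ambient isotopy $g_t$.
Then $g_t'=\psi_0^{-1}g_t^{-1}\psi_t$ is the identity near $B^0$.
\end{proof}

A \emph{chart} for a regular $\psi$ is a germ along $V$ of a topological open embedding $c$ into $N$ with the following properties.
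The preimages of $A$ and $\psi(B^0)$ are the planes of $V_A$ and $V_B$, the map $c$ is smooth near $V_A$, and $\psi^{-1}c$ is smooth near $V_B$.
Orientations and types are as for fingers.
The \emph{finger move} along $c$ is the path $\Phi_c(t)=cr_tc^{-1}\psi$, which ends at a regular homeomorphism.
For a collection $\mathbf c$ of disjoint charts, $\Phi_{\mathbf c}$ denotes the simultaneous move.

Let $s_t$ be a smooth flow on $N$ which, for $|t|\le1$, translates $B^0$ through disjoint parallel copies.

\begin{lemma}\label{lem:static}
Let $Z$ be $B^0$, or one of the two $3$-manifolds $\bigcup_{0\le t\le1}s_{\pm t}(B^0)$.
Let $\psi$ be a homeomorphism which is smooth near $\partial Z\cap\psi^{-1}(A)$, with $\psi(\partial Z)$ transverse to $A$.
After an isotopy of $\psi$ that is supported arbitrarily near $Z$ and fixed near $\partial Z$, the map $\psi$ is smooth near $L=Z\cap\psi^{-1}(A)$ and $\psi(Z)$ is transverse to $A$.
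\end{lemma}

\begin{proof}
Put $A^*=\psi^{-1}(A)$.
If $Z$ has boundary, enlarge it by an open collar.
Choose a smooth normal bundle of $Z$ such that $A^*$ is a union of fibers near $A^*\cap\partial Z$.
By topological transversality \cite[9.5A]{FQ}, \cite{Q88}, we may assume that $L$ is a locally flat submanifold of $Z$, and that near $Z$ the surface $A^*$ is the union of the fibers over $L$.
Since $\dim Z\le3$, an isotopy of $Z$, extended over the normal bundle, makes $L$ smooth.
Now $A^*$ is a smooth submanifold near $L$, transverse to $Z$.

The remaining isotopies preserve $A^*$.
First smooth the surface homeomorphism $\psi\colon A^*\to A$ near $L$, and extend that isotopy over a normal bundle of $A$.
Next, by \cite[9.3A]{FQ}, choose a normal bundle of $A^*$ that is smooth near $L$ and agrees with $\psi^{-1}(\nu A)$ near $\partial L$ and outside a small neighborhood of $L$.
By the uniqueness part of the same theorem, we may isotope $\psi$ to a vector bundle map from this bundle to $\nu A$.
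Finally, approximate the bundle map near $L$ by a smooth one.
All the steps are relative to a neighborhood of $\partial L=A^*\cap\partial Z$.
Cutting them off close to $A^*$ by isotopy extension gives the stated supports.
\end{proof}

\begin{lemma}\label{lem:generic}
Every loop in $\Homeo(N)$ based at the identity is homotopic to a concatenation of regular paths, finger moves, and reversed finger moves.
\end{lemma}

\begin{proof}
Call a path $\psi g_t$ \emph{idle} if $g_0=\id$ and $g_t$ is the identity near $B^0$.
Call a path $\psi s_{\pm t}$, $0\le t\le1$, a \emph{slide}.
By fragmentation \cite[Corollary~1.3]{EK}, the loop is a pointwise product of isotopies, each of which is the identity near $B^0$ or near $s_1(B^0)$.
An isotopy of the second kind is $s_1g_ts_{-1}$ with $g$ of the first kind, and is homotopic rel endpoints to $s_tg_ts_{-t}$.
Pointwise products are homotopic to concatenations.
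We may therefore assume that the loop alternates between idle paths and slides, beginning and ending with idle paths.

Along an idle path the germ at $B^0$ is constant.
Lemma~\ref{lem:static} with $Z=B^0$ gives an ambient isotopy $l_a$, $0\le a\le1$, supported near the image of $B^0$, such that left composition with $l_1$ makes the idle path regular.
For the first and last idle paths take $l_a=\id$.
The images of $B^0$ at the two ends of a slide $\psi s_{\pm t}$ are disjoint.
So the isotopies $l$ and $l'$ for the preceding and following idle paths can be supported in disjoint neighborhoods of these images.
Deform the slide through the slides $l_al'_a\psi s_{\pm t}$.
The gap at its initial point is filled by the idle path $l_al'_{a'}\psi$, $0\le a'\le a$, and similarly at its terminal point.
This is a homotopy of based loops, after which all idle paths are regular.

Now apply Lemma~\ref{lem:static} to each slide $\psi s_{\pm t}$, with $Z$ the trace of $B^0$.
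The isotopy of $\psi$ is fixed near $\partial Z$, so it only adds regular idle paths at the ends of the slide.
After a further smooth perturbation, $t$ restricts to a Morse function on the $1$-manifold $L$ with distinct critical values.
Between critical values the slide is a regular path.
Near a critical point $\psi$ is smooth, and $s_{\pm t}(B^0)$ passes through a generic tangency with the smooth surface $\psi^{-1}(A)$.
Up to regular paths, this is a finger move or its reverse in a small ball.
\end{proof}

\subsection{A normal form}

\begin{lemma}\label{lem:normal}
Every loop in $\Homeo(N)$ based at the identity is homotopic to $\rho*\lambda*\bar\rho$, where $\rho$ is the smooth isotopy defining some standard pair, and $\lambda$ is a regular loop based at $\rho_1$.
\end{lemma}

\begin{proof}
Isotopies of charts for $\psi$ are required to be smooth near $V_A$ and, after composing with $\psi^{-1}$, near $V_B$.
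We use four moves.

(a) If $\mathbf c_a$ is an isotopy of collections of disjoint charts, then $a\mapsto\Phi_{\mathbf c_a}(1)$ is a regular path.
So $\Phi_{\mathbf c_0}$ is homotopic to $\Phi_{\mathbf c_1}$ followed by a regular path.
In particular, charts may be shrunk toward their cores.

(b) If $c$ is a chart for $\psi$ and $g_a\psi g_a'$ is a regular path as in Lemma~\ref{lem:regular}, then $g_ac$ is a chart for $g_a\psi g'_a$.
The square $(a,t)\mapsto g_acr_tc^{-1}\psi g_a'$ lets us replace a regular path followed by a finger move with a finger move followed by a regular path.
The same holds for collections.

(c) Let $\mathbf c$ and $c$ be a collection and a chart for the same $\psi$.
Move the ends of the core of $c$ within $A$ and $\psi(B^0)$, and then move its interior by topological general position, so that it misses the cores of $\mathbf c$.
After shrinking, the charts are disjoint and the moves commute.
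So, up to regular paths, $\overline{\Phi_{\mathbf c}}*\Phi_c$ can be replaced by $\Phi_c*\overline{\Phi_{\mathbf c}}$.

(d) Let $c$ be a chart for the endpoint of $\Phi_{\mathbf c}$.
As in (c), make $c$ disjoint from the Whitney disks of $\mathbf c$.
Each chart of $\mathbf c$ is a regular neighborhood of its Whitney disk.
So we can push $c$ out of these charts, by isotopies that are smooth in their coordinates and preserve the two sheets.
This is an isotopy of charts.
Hence $\Phi_{\mathbf c}*\Phi_c$ is homotopic to one simultaneous move followed by a regular path.

Write the loop as in Lemma~\ref{lem:generic}.
Append $\Phi_c*\overline{\Phi_c}$ for one finger $c$ of each type.
We claim that each initial segment is homotopic rel endpoints to some $\Phi_{\mathbf c}*\lambda*\overline{\Phi_{\mathbf c'}}$ with $\lambda$ regular.
Argue by induction on the number of pieces.
A further regular path is absorbed into $\lambda$ by (b).
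A further reversed finger move is absorbed into $\mathbf c'$ by (d).
A further finger move is moved to the left by (c) and (b), and absorbed into $\mathbf c$ by (d).

For the whole loop, $\mathbf c$ and $\mathbf c'$ are collections of charts for the identity, and every type occurs.
Regular paths preserve the numbers $|A_i\cap\psi(B^0_j)|$, so the two collections have the same number of charts of each type.
Each chart is smooth near $V_A\cup V_B$.
By Quinn's smoothing of $1$-handles \cite[8.1]{FQ}, an isotopy supported away from $V_A\cup V_B$ makes it smooth near its core.
After shrinking, it is a finger.
By Lemma~\ref{lem:fingers} and (a), we may replace both collections with the one defining a standard pair.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proposition}\label{prop:loops}
If $\phi$ is a loop in $\Homeo(W_k)$ based at the identity, then $\delta(\phi)\in\mu(\Theta)$.
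\end{proposition}

\begin{proof}
Take $\rho$ and $\lambda$ from Lemma~\ref{lem:normal}, and let $B=\rho_1B^0$.
As $\rho$ is smooth, $\delta(\phi)=\delta(\lambda)$.
By Lemma~\ref{lem:regular}, $\lambda_t=g_t\rho_1g_t'$.
Then $f_t=\rho_1(g'_t)^{-1}\rho_1^{-1}$ is a path from the identity in $\cH_B$, and
\[
\lambda_t\rho_1^{-1}=g_tf_t^{-1}.
\]
Since $\lambda$ is a loop, $g_1=f_1$, and this homeomorphism lies in $\cH_A\cap\cH_B$.
Proposition~\ref{prop:pairs} gives a path in $\cH_A\cap\cH_B$ from it to a diffeomorphism $h\in G$.
Prolong both $g$ and $f$ by this path.
This prolongs the loop $g_tf_t^{-1}$ by a constant path.
Lemma~\ref{lem:surgery} now gives
\[
\delta(\phi)=\delta(g)-\delta(f)=\mu(h_A)-\mu(h_B)\in\mu(\Theta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:generate} and~\ref{prop:loops} give $\pi_5F=\mu(\Theta)$.
By \cite[Theorem~4 and its proof]{GH}, $\Theta$ is generated by $\theta$ and $2\theta=0$.
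\end{proof}

\end{document}
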